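# The exact surface tension of Gamma-disordered dimers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the quenched free energy of the dimer model with independent Gamma edge weights, on the honeycomb and square lattices, at every slope and every disorder strength. The surface tension is real-analytic and strictly convex, and its Hessian determinant exceeds the value $\pi^2$ shared by all periodic models. Disorder changes the Pokrovsky–Talapov exponent $3/2$ to $2$. The proof uses Ciucu's method of weight patterns that recur under urban renewal, applied in law on a cylinder, together with a maximum principle.

## 1. Introduction

For periodic edge weights, the free energy of the planar dimer model is known at every slope [CKP, KOS]. For independent random weights, the problem amounts to finding the quenched free energy of a positive density of non-intersecting directed polymers. It goes back to Kardar and Nelson [KN]. The best previous results are these.

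- Kardar [Ka] and Emig–Kardar [EK] treated continuum polymers at positive density by the non-rigorous replica Bethe ansatz. De Luca and Le Doussal [DL] recently treated two polymers on a cylinder, also by replicas.
- For Gamma weights, the free energy of one path is known [CSS, OO]. Johnston and O'Connell [JO] proved that the free energy is additive over a fixed number of paths, and gave a heuristic variational description for a macroscopic number. Related stationary measures appear in [BLD, CGS].
- There are rigorous results for dimers whose disorder is constant along rows [MT, BPZ].
- Duits and Van Peski [DV] showed that Gamma weights stay independent under domino shuffling, and computed the total free energy of the Aztec diamond. That quantity mixes the contributions of many slopes and does not give the bulk free energy at any one of them.

To my knowledge, no formula for the bulk free energy at a non-frozen slope has been proved for any planar dimer model with i.i.d. disorder. We obtain one at all slopes, for the weights of [DV] and for their honeycomb analogue.

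### Results

Let $\psi=\Gamma'/\Gamma$, and let $\mathrm{Ga}(s)$ be the Gamma law of shape $s$ and scale 1. For $(c,v)\in\mathbb H=\mathbb R\times(0,\infty)$ and $l\ge0$, let $\xi_l$ be the unique root in $(c+l,c+l+1)$ of
$$\xi=\pi v\cot\pi(\xi-c).$$
Define
$$\omega(c,v)=\sum_{l\ge0}\frac{v}{\xi_l^2+v+\pi^2v^2},\qquad 
\lambda(c,v)=\psi(1)+\sum_{l\ge0}\Big(\frac1{l+1}-\frac{\xi_l}{\xi_l^2+v+\pi^2v^2}\Big).$$
Lemma 4 shows that $(\rho,h)=(\omega,\lambda)$ is a diffeomorphism from $\mathbb H$ onto $\Sigma=(0,1)\times\mathbb R$. We therefore regard $c$ and $v$ as functions of $(\rho,h)$.

**Honeycomb lattice.** On $\mathbb Z_n\times\mathbb Z_T$, give the step $(j,i)\to(j,i+1)$ an independent weight $g_{j,i}\sim\mathrm{Ga}(\alpha)$. Give the step $(j+1,i)\to(j,i+1)$ weight $e^h$. Let $Z^k_{n,T}$ be the total weight of the families of disjoint closed paths that occupy $k$ sites in each row. This is the honeycomb dimer model with edge weights $1,e^h,g$.

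**Theorem 1.** *Let $\alpha>0$, $h\in\mathbb R$ and $k/n\to\rho\in[0,1]$. Almost surely,*
$$\lim_{n\to\infty}\lim_{T\to\infty}\frac{\log Z^k_{n,T}}{nT}=H_\alpha(\rho,h),$$
*where $H_\alpha$ is the continuous function on $[0,1]\times\mathbb R$ with $H_\alpha(0,h)=0$ and*
$$\partial_\rho H_\alpha=\lambda(c+\alpha,v),\qquad \partial_hH_\alpha=\omega(c+\alpha,v)\quad\text{on }\Sigma. \tag{1}$$

**Square lattice.** Take a white and a black copy of $\mathbb Z_n\times\mathbb Z_T$. Join the black vertex $(j,i)$ to four white vertices as follows.

| white neighbour | $(j,i)$ | $(j+1,i)$ | $(j,i+1)$ | $(j+1,i+1)$ |
|---|---|---|---|---|
| direction | SW | SE | NW | NE |
| weight | $e^{\ell}g_{j,i}$ | $e^{\ell+h}$ | $\tilde g_{j,i}$ | $e^h$ |

Here $g_{j,i}\sim\mathrm{Ga}(\alpha)$ and $\tilde g_{j,i}\sim\mathrm{Ga}(\beta)$ are all independent. These are the weights of [DV] in a magnetic field $(h,\ell)$. Let $Z_{n,T}$ be the dimer partition function.

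**Theorem 2.** *For all $\alpha,\beta>0$ and $h,\ell\in\mathbb R$, almost surely,*
$$\lim_{n\to\infty}\lim_{T\to\infty}\frac{\log Z_{n,T}}{nT}=\max_{0\le\rho\le1}\big[H_\alpha(\rho,h)+H_\beta(1-\rho,h)+\rho\ell\big].$$

Put $S=H_\alpha(\rho,h)$ for the honeycomb lattice and $S=H_\alpha(\rho,h)+H_\beta(1-\rho,h)$ for the square lattice. The *surface tension* is the Legendre transform $\sigma(\rho,s)=\sup_h(sh-S)$. The non-frozen slopes are $0<s<\rho<1$ and $(\rho,s)\in(0,1)^2$, respectively.

**Corollary 3.**

(i) *On the non-frozen slopes, $\sigma$ is jointly real-analytic in the slope and the Gamma parameters. Its Hessian is positive definite, and*
$$\det\operatorname{Hess}\sigma=\pi^2+1/v,\qquad v=v(\rho,\partial_s\sigma).$$

(ii) *Let $h=\psi(c_0)$ with $c_0>0$. Then $H_\alpha(\rho,h)=\rho\,\psi(c_0+\alpha)-\frac12B\rho^2+O(\rho^3)$, where*
$$B=\frac{\psi'(c_0)\psi''(c_0+\alpha)-\psi''(c_0)\psi'(c_0+\alpha)}{\psi'(c_0)^2}>0 .$$

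(iii) *On the square lattice, give the SW and NW edges independent $\mathrm{Exp}(1)$ costs, and give the other edges cost $\delta>0$. In the same iterated limit, the minimum cost of a perfect matching, per black vertex, tends to $1+\delta-\sqrt{1+\delta^2}$.*

Part (i) shows that the bulk free energy has no phase transition at any temperature or non-frozen slope, in line with the prediction of [ZLH]. For periodic weights, the determinant equals $\pi^2$ throughout the liquid phase [KOS].

In (ii), the first term is the known one-path free energy, which our proof does not use. Without disorder, the next term has order $\rho^3$. The $\rho^2$ term makes the density grow linearly in the excess chemical potential, and the free energy quadratically, as predicted in [KN].

### Method

Ciucu [C] counts matchings by applying urban renewal [P] until the weight pattern returns to itself, adding auxiliary parameters when necessary. We do this in law. We attach a parameter to each column of a cylinder. One urban renewal exchanges two parameters, and after $n(n-1)$ renewals the pattern recurs. This identifies the invariant measure of the random transfer matrix for every $k$ (Section 4).

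The normalizing constant of this measure satisfies a bilinear equation and has no zeros in a strip (Section 5). Together these facts give a maximum principle, which determines its asymptotics (Section 6) and then the free energy (Section 7).

## 2. The explicit functions

Write $\kappa=\pi^2+1/v$. The letter $C$ denotes a constant that may change from line to line.

**Lemma 4.**

(a) *The functions $\omega,\lambda$ are real-analytic, with $\lambda_c=\omega_v$ and $\lambda_v=-\kappa\omega_c$. For $c>0$ they extend analytically across $v=0$, and*
$$\omega=v\psi'(c)+O(v^2),\qquad\lambda=\psi(c)-v\psi''(c)+O(v^2). \tag{2}$$

(b) *We have $\omega(-c,v)=1-\omega(c,v)$, $\lambda(-c,v)=\lambda(c,v)$ and $\omega_c<0$.*

(c) *The map $(\omega,\lambda):\mathbb H\to\Sigma$ is a diffeomorphism. Its inverse extends analytically to $[0,1]\times\mathbb R$, where $v/(\rho(1-\rho))$ is analytic and positive. On $\Sigma$,*
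$$c_h=v_\rho,\qquad c_\rho=-\kappa v_h. \tag{3}$$

(d) *Uniformly on $\Sigma$, $c+\mathrm i\pi v=e^{h+\mathrm i\pi\rho}+O(1)$ and $\rho(1-\rho)\le C(1+h^2)v$. As $h\to-\infty$, $(c,v)\to(0,0)$ uniformly in $\rho$.*

*Proof.* (a) Define $\theta(c,v)\in(0,1)$ by $\pi v\cot\pi\theta=c+\theta$, so that $\xi_l=c+l+\theta(c+l,v)$. Put $b=\sqrt{v+\pi^2v^2}$. Implicit differentiation gives
$$-\theta_c=\frac1{1+\pi^2v\csc^2\pi\theta}=\frac v{\xi_0^2+b^2},\qquad \theta_v=-\pi\cot(\pi\theta)\,\theta_c=\frac{\xi_0}{\xi_0^2+b^2}.$$
Since $\theta_v=-\partial_c\log\sin\pi\theta$, we get $\theta_{vv}=\partial_c(\pi^2\cot^2(\pi\theta)\,\theta_c)$. Hence
$$v(\theta_{vv}+\kappa\theta_{cc})=\partial_c\big[(1+\pi^2v\csc^2\pi\theta)\theta_c\big]=0 .$$

Near a point with $v>0$, or with $v=0<c$, the functions $\theta(c+l,v)$ extend holomorphically to a common complex neighbourhood. There they equal $v/(l+1)+O(l^{-2})$. Thus
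$$\Theta=\psi(1)v+\sum_{l\ge0}\Big(\frac v{l+1}-\theta(c+l,v)\Big)$$
is analytic, $(\omega,\lambda)=(\Theta_c,\Theta_v)$, and $\Theta_{vv}+\kappa\Theta_{cc}=0$. The expansion $\theta=v/c-v^2/c^3+O(v^3)$ gives (2).

(b) The function $f=-\theta_c$ is symmetric about $c=-\frac12$ and has negative derivative to the right of that point. So $\omega(c,v)+\omega(-c,v)=\sum_{l\in\mathbb Z}f(c+l,v)$. Substituting $s=\cot\pi\theta$, the Fourier coefficients of this periodic function are
$$\int_{\mathbb R} e^{2\pi\mathrm i jc}f\,dc=\int_{\mathbb R}e^{2\pi^2\mathrm i jvs}\Big(\frac{s-\mathrm i}{s+\mathrm i}\Big)^j\frac{ds}{\pi(1+s^2)} .$$
This is 1 for $j=0$. It is 0 for $j\ge1$, by closing the contour upwards. So the sum is identically 1. Then $\lambda_c=\omega_v$ is odd in $c$, and $\lambda$ is even. Finally $\omega_c<0$ holds termwise for $c\ge0$, and hence everywhere.

(c), (d) By (b), it suffices to study the boundary behaviour for $c\ge0$. When $R=|c+\mathrm ib|$ is large,
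$$\lambda+\mathrm i\frac bv\omega=\psi(1)+\sum_l\Big(\frac1{l+1}-\frac1{\xi_l+\mathrm ib}\Big)=\psi(c+\mathrm ib)+O(1/R).$$
Also $b-\pi v=O(1)$ and $\omega/v=O(1/R)$. Therefore
$$\lambda+\mathrm i\pi\omega=\log(c+\mathrm i\pi v)+O(1/R). \tag{4}$$

As $(c,v)\to(0,0)$, we have $\theta\to0$, so $\xi_0(\xi_0-c)\sim v$. Put $R_0=\sqrt{c^2+4v}$. Then $\xi_0\sim(c+R_0)/2$ and $\xi_0^2+b^2\sim\xi_0R_0$. The terms with $l\ge1$ contribute $O(v)$ to $\omega$ and $O(1)$ to $\lambda$. Hence
$$\lambda\sim-1/R_0,\qquad \omega=\tfrac12(1-c/R_0)+o(1),\qquad\omega\le Cv\lambda^2. \tag{5}$$
For $c\ge0$ away from the origin, the series gives $\omega\le Cv$.

By (2), (4), (5) and (b), the map $\mathbb H\to\Sigma$ is proper. Its Jacobian is $-\kappa\omega_c^2-\omega_v^2<0$, so it is a covering map, and hence a diffeomorphism. On $v=0$, $c\ne0$, the Jacobian is $-\psi'(|c|)^2\neq0$, which gives the extension. Inverting the Jacobian matrix gives (3). The estimates above give (d). ∎

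Define
$$\mathcal N[G]=G_{\rho\rho}-\log(-G_{hh})+\pi^2G_{hh},\qquad L=\partial_\rho^2+\kappa\,\partial_h^2,$$
and put $E(h)=\max(h,0)+\log(2+|h|)$. We say that a function *vanishes at the boundary of $\Sigma$* if it tends to 0 along every sequence that leaves all compact subsets of $\Sigma$.

**Lemma 5.**

(a) *There is a smooth function $F$ on $\Sigma$ with $F_{hh}=-v$, $\mathcal N[F]=0$, and*
$$\big|F+\pi^{-1}e^h\sin\pi\rho\big|\le C\rho(1-\rho)E(h). \tag{6}$$
*In particular, $L$ is the linearization of $\mathcal N$ at $F$.*

(b) *The function $H_\alpha$ of Theorem 1 exists and satisfies $LH_\alpha=0$. Moreover, $H_\alpha-\rho\max(h,\psi(\alpha))$ vanishes at the boundary of $\Sigma$.*

*Proof.* (a) Let $\mathcal G(\rho,\rho')=\min(\rho,\rho')-\rho\rho'$, which is at most $\rho(1-\rho)$. Set
$$F(\rho,h)=-\int_0^1\mathcal G(\rho,\rho')\,(\log v+\pi^2v)(\rho',h)\,d\rho' .$$
Then $F_{\rho\rho}=\log v+\pi^2v$. By (3),
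$$\partial_h^2(\log v+\pi^2v)=(\kappa v_h)_h=-v_{\rho\rho}.$$
Since $v=0$ at $\rho=0,1$, it follows that $F_{hh}=-v$. Lemma 4(d) gives $\pi v=e^h\sin\pi\rho+O(1)$ and $\int_0^1|\log v|\,d\rho\le CE(h)$. These imply (6).

(b) Write $\omega^\alpha=\omega(c+\alpha,v)$ and $\lambda^\alpha=\lambda(c+\alpha,v)$. The chain rule, Lemma 4(a) and (3) give
$$\partial_h\lambda^\alpha=\partial_\rho\omega^\alpha,\qquad\partial_\rho\lambda^\alpha+\kappa\,\partial_h\omega^\alpha=0 .$$
Since $\omega^\alpha=0$ at $\rho=0$, the function $H_\alpha=\int_0^\rho\lambda^\alpha\,d\rho'$ satisfies (1) and $LH_\alpha=0$.

Let $D=H_\alpha-\rho\max(h,\psi(\alpha))$. Uniformly in $\rho$, we have $\lambda^\alpha\to\psi(\alpha)$ as $h\to-\infty$, by Lemma 4(d). Likewise $\lambda^\alpha-h\to0$ as $h\to+\infty$, by (4). So $D\to0$ uniformly as $|h|\to\infty$.

For bounded $h$, clearly $D\to0$ as $\rho\to0$. As $\rho\to1$, we have $(c,v)\to(-\psi^{-1}(h),0)$. Thus $\omega^\alpha\to\mathbf 1_{h>\psi(\alpha)}$ for $h\neq\psi(\alpha)$, and $\partial_hD\to0$ boundedly. Integrating from a very negative value of $h$ gives $D\to0$. ∎

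## 3. Transfer matrices

From now on $n\ge3$, $m=n-k$ and $q=e^{nh}$. Let $M_k(g)$ be the one-row transfer matrix of the path model, indexed by the $k$-subsets $I$ of $\{1,\dots,n\}$. Conjugation by the diagonal matrix $\exp(h\sum_{j\in I}j)$ turns it into $\wedge^kA(g)$, where
$$A(g)=\operatorname{diag}(g_1,\dots,g_n)+\sum_{j<n}E_{j,j+1}+(-1)^{k-1}qE_{n,1}.$$

For independent $g_j\sim\mathrm{Ga}(s_j)$, let $\Lambda_k(\mathbf s)$ be the top Lyapunov exponent of i.i.d. products of $M_k(g)$. A scalar argument means that all the $s_j$ are equal.

The matrix $M_k$ is nonnegative and irreducible, with positive diagonal. So a product of a fixed number of copies has positive, log-integrable entries. Traces of long products therefore grow at the same rate as norms, and $T^{-1}\log Z^k_{n,T}\to\Lambda_k(\alpha)$ almost surely.

**Lemma 6.**

(a) *If $\mathbf s\le\mathbf s'$, then $kh\le\Lambda_k(\mathbf s)\le\Lambda_k(\mathbf s')\le\Lambda_k(\mathbf s)+\sum_j(\psi(s_j')-\psi(s_j))$.*

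(b) *$\Lambda_k(\alpha)$ is concave in $k$. It is convex and $k$-Lipschitz in $h$.*

(c) *For $0<\nu\le1$ and $g\sim\mathrm{Ga}(\alpha)$, put $\psi_\nu=\nu^{-1}\log\mathbb Eg^\nu$, which tends to $\psi(\alpha)$ as $\nu\to0$. For $0<k<n$,*
$$k\max(h,\psi(\alpha))\le\Lambda_k(\alpha)\le k\max(h,\psi_\nu)+\frac1\nu\min\Big\{\log\binom nk,\ ke^{-\nu|h-\psi_\nu|}\Big\}.$$
*Also $\Lambda_0=0$ and $\Lambda_n(\alpha)/n\to\max(h,\psi(\alpha))$.*

*Proof.* (a) Letting every path move at every step gives the bound $kh$. Couple the weights so that $g\le g'$. Then, entrywise, $M_k(g)\le M_k(g')\le M_k(g)\prod_j(g'_j/g_j)$.

(b) Let $A'$ be $A$ with the corner sign reversed. In the gauge above, $\wedge^{k\pm1}A'=M_{k\pm1}$, and $|\wedge^kA'|\le M_k$ entrywise. Now apply the singular value inequality $\|\wedge^{k-1}B\|\,\|\wedge^{k+1}B\|\le\|\wedge^kB\|^2$ to products $B$ of copies of $A'$. The claims about $h$ hold because $Z^k_{n,T}$ is a polynomial in $e^h$ of degree at most $kT$ with nonnegative coefficients.

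(c) For the lower bound, let all paths move or let all paths stay. For the upper bound, use
$$\mathbb E\log Z\le\nu^{-1}\log\sum_{\text{configurations}}\mathbb E[\text{weight}^\nu].$$
The matrix with entries $\mathbb E[(M_k)_{JI}^\nu]$ has column sums at most $\binom nk e^{\nu k\max(h,\psi_\nu)}$. They are also at most $(e^{\nu h}+e^{\nu\psi_\nu})^k$. Finally, $\Lambda_n=\mathbb E\log(q+\prod g_j)$, and the law of large numbers applies. ∎

## 4. The invariant measure

### Coordinates

Let $0<k<n$. Let $\mathcal X_k$ be the set of real $k\times n$ matrices with all maximal minors $\Delta_I$ positive, modulo $GL_k^+$. Extend the columns by $V_{j+n}=(-1)^{k-1}qV_j$, and write $[j_1,\dots,j_k]$ for the corresponding minor.

The matrix $A(g)$ acts on $\mathcal X_k$ by $V_j\mapsto g_jV_j+V_{j+1}$. On the vector $(\Delta_I)$, this is the action of $\wedge^kA(g)$.

Define
$$p_j=[j,\dots,j+k-1],\qquad r_j=\frac{p_{j+1}}{p_j},\qquad w_j=\frac{[j,\dots,j+k-2,\,j+k]}{p_j},\qquad W=\sum_{j=1}^nw_j .$$
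The sequences $r_j$ and $w_j$ are positive and $n$-periodic. For $0\le i\le k$ and $0\le j\le m$, put
$$P_{ij}=[1,\dots,k-i,\ k-i+j+1,\dots,k+j],$$
and for $i,j\ge1$ put $t_{ij}=P_{ij}/P_{i-1,j-1}$.

Add to this $k\times m$ grid a source with $t_{0,1}=1$ and a sink with $t_{k,m+1}=q$. Direct the nearest-neighbour edges towards increasing $i$ or $j$. For an edge $e$, put $t_e=t_{\rm head}/t_{\rm tail}$. Let $d_l$ be the product of the grid entries on the diagonal $j-i=l-k$, excluding source and sink, with $d_0=d_n=1$.

The next lemma is standard: $W$ is the mirror superpotential of the Grassmannian [MR].

**Lemma 7.**

(a) *The map $t:\mathcal X_k\to\mathbb R_{>0}^{km}$ is a bijection. The measure $\Omega=\prod dt_{ij}/t_{ij}$ is invariant under the shift $V_j\mapsto V_{j+1}$.*

(b) *Put $I^*=\{n+1-j:j\notin I\}$. The rule $\Delta^*_{I^*}=\Delta_I$ defines a bijection $\mathcal X_k\to\mathcal X_m$ that transposes $t$ and fixes $p_1$.*

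(c) *We have $W=\sum_et_e$, and $r_l=q^{\mathbf 1_{l>m}}d_l/d_{l-1}$ for $1\le l\le n$.*

*Proof.* (a) Make the first $k$ columns the identity. Up to row reversal and fixed signs, the $P_{ij}$ are the initial minors of the remaining block. These freely parametrize totally positive matrices [FZ].

The map from entries to the $P_{ij}$ is triangular, with diagonal derivatives $\pm P_{i-1,j-1}$. So $\Omega$ is a constant times Lebesgue measure divided by $p_1\cdots p_n$. This is the quotient by $GL_k$ of $d^{kn}V/(p_1\cdots p_n)$, which is shift invariant.

(b) This is the usual duality given by orthogonal complements. From the definitions, $P^*_{ji}=P_{ij}$.

(c) Telescoping along diagonals gives $p_{l+1}=q^{\max(l-m,0)}d_lp_1$, which proves the formula for $r_l$. Directly, $w_1=t_{11}$ and $w_{m+1}=q/t_{km}$.

For $1\le j<m$, let $\hat P_{ij}$ be $P_{ij}$ with its last index raised by one, and set $\hat P_{0j}=0$. The three-term Plücker relation gives
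$$\frac{\hat P_{ij}}{P_{ij}}-\frac{\hat P_{i-1,j}}{P_{i-1,j}}=\frac{t_{i,j+1}}{t_{ij}} .$$
Summing over $i$ gives $w_{j+1}=\sum_it_{i,j+1}/t_{ij}$. The remaining terms follow from (b), because $w_{m+1+l}=w^*_{k+1-l}$ for $1\le l<k$. ∎

For $a\in\mathbb R^n$, with indices read modulo $n$, define
$$\tau_k=\int_{\mathcal X_k}\prod_{j=1}^nr_j^{a_j}\,e^{-W}\,\Omega,\qquad \mu_a=\frac1{\tau_k}\prod_{j=1}^n r_j^{a_j}\,e^{-W}\,\Omega .$$
Every grid vertex lies on a path from source to sink. So $W$ grows exponentially in $\|\log t\|$, the integral converges, and $\log t$ has all moments. By Lemma 7(a), shifting $V$ corresponds to rotating $a$.

### Recurrence under urban renewal

Let $X_j(\gamma)$ replace $V_j$ by $V_j+\gamma V_{j-1}$, periodically in $j$. The next lemma combines a property of geometric crystals [BK] with a classical identity for generalized inverse Gaussian laws (see [LS]).

**Lemma 8.** *Suppose $a_j>a_{j-1}$, and let $a'$ be $a$ with these two entries exchanged. If $V\sim\mu_a$ and $\gamma\sim\mathrm{Ga}(a_j-a_{j-1})$ are independent, then $X_j(\gamma)V\sim\mu_{a'}$.*

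*Proof.* By rotation, take $j=2$. The only $P_{ij}$ that changes is $P_{k1}$, which gains $\gamma P_{k-1,1}$. So $Y=t_{k1}/t_{k-1,1}$ becomes $Y+\gamma$, and the other coordinates are fixed.

Fix those coordinates and put $B=t_{k2}/t_{k-1,1}$. By Lemma 7(c), up to a factor symmetric in $a_1$ and $a_2$, the unnormalized Laplace transform of $Y$ is
$$I(a_1,a_2)=\int_0^\infty Y^{a_1}(B/Y)^{a_2}e^{-(1+z)Y-B/Y}\,\frac{dY}Y .$$
The substitution $Y\mapsto B/((1+z)Y)$ gives $I(a_2,a_1)=(1+z)^{a_1-a_2}I(a_1,a_2)$. The prefactor is $\mathbb Ee^{-z\gamma}$. ∎

**Proposition 9.** *Let $s>\max_ja_j$. If $V\sim\mu_a$ and $g_j\sim\mathrm{Ga}(s-a_j)$ are all independent, then $A(g)V\sim\mu_a$. Moreover,*
$$\Lambda_k(s-a)=\mathbb E\log\sum_{l=0}^kg_1\cdots g_l\,t_{k-l,1}. \tag{7}$$

*Proof.* Direct multiplication gives $A(g)X_j(\gamma)=X_j(\gamma')A(g')$, where
$$g'_{j-1}=g_{j-1}+\gamma,\qquad g'_j=\frac{g_jg_{j-1}}{g_{j-1}+\gamma},\qquad\gamma'=\frac{g_j\gamma}{g_{j-1}+\gamma},$$
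and the other weights are unchanged. This is urban renewal at one face, with cell factor $g_{j-1}+\gamma$.

Let $\mathsf A_a$ be the random map $A(g)$ in the statement, and let $\mathsf X$ be the random map of Lemma 8. For the composition $\mathsf A_{a'}\mathsf X$, the variables $(g_{j-1},g_j,\gamma)$ have shapes $(s-a_j,\ s-a_{j-1},\ a_j-a_{j-1})$. The sum of two independent Gamma variables is independent of their ratio. Hence $(g'_{j-1},g'_j,\gamma')$ are independent Gamma variables with shapes $(s-a_{j-1},\ s-a_j,\ a_j-a_{j-1})$. That is,
$$\mathsf A_{a'}\mathsf X\overset d=\mathsf X\mathsf A_a,$$
with independent factors on each side.

Suppose first that $a$ has a unique largest entry. Move it one place to the left $n(n-1)$ times. Every other entry then moves $n$ places to the right, so the pattern $a$ recurs. Let $\mathsf R$ be the product of the corresponding independent maps $\mathsf X$. Then $\mathsf R$ preserves $\mu_a$, and $\mathsf A_a\mathsf R\overset d=\mathsf R\mathsf A_a$. Therefore the law of $\mathsf A_aV$ is also stationary for $\mathsf R$.

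On minors, $\mathsf R$ acts by a nonnegative matrix with positive diagonal. This matrix is irreducible, because every $X_j$ occurs. So a product of a fixed number of copies is entrywise positive, and it strictly contracts Hilbert's projective metric by Birkhoff's theorem. Thus $\mathsf R$ has only one stationary law on $\mathcal X_k$, and $\mathsf A_aV\sim\mu_a$. General $a$ follows by continuity.

By multilinearity, the sum in (7) is the factor by which $A(g)$ multiplies $p_1$. Under iteration, the increments of $\log p_1$ are stationary and integrable. The law of $\|\Delta\|/p_1$ does not change, and $\|\Delta\|$ grows at rate $\Lambda_k(s-a)$ because all $\Delta_I>0$. The ergodic theorem gives (7). ∎

The next lemma expresses the free energy, up to a small error, as a derivative of $\log\tau_k$.

**Lemma 10.** *Let $a$ have $N$ consecutive entries equal to $\alpha>0$ and the rest equal to $0$, where $1\le N\le n-k$. Put $\Lambda^\circ=N^{-1}\partial_\alpha\log\tau_k$. For every $s>\alpha$,*
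$$kh\le\Lambda^\circ\le\Lambda_k(\alpha)\le\Lambda^\circ+k\big(\psi(s)-\psi(\alpha)\big)+N\big(\psi(s)-\psi(s-\alpha)\big).$$

*Proof.* Rotate any chosen entry $\alpha$ into position 1, and let $s\downarrow\alpha$ in (7). Then $g_1\downarrow0$ under a monotone coupling. The right side tends to $\mathbb E\log t_{k1}=\mathbb E\log r_1=\partial_{a_1}\log\tau_k$. Since $\Lambda_k$ is rotation invariant,
$$\Lambda^\circ=\lim_{s\downarrow\alpha}\Lambda_k(s-a).$$
Lemma 6(a) now gives the first two inequalities. It also gives
$$\Lambda_k(\alpha)\le\Lambda_k(s)\le\Lambda_k(s-a)+N(\psi(s)-\psi(s-\alpha)).$$

Next rotate so that $a_1=\dots=a_k=0$. Formula (7) then involves only $g_1,\dots,g_k\sim\mathrm{Ga}(s)$, and $\mu_a$ does not depend on $s$. The monotone coupling gives $\Lambda_k(s-a)\le\Lambda^\circ+k(\psi(s)-\psi(\alpha))$. ∎

## 5. Two properties of $\tau_k$

Regard $\tau_k$ as a function of $x=\log q$, and put $\bar a=\frac1n\sum a_j$. Rescaling $V_j$ by $q^{j/n}$ gives
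$$\tau_k(x)=e^{k\bar ax}\int\prod r_j^{a_j}\exp(-e^{x/n}W)\,\Omega,$$
where $r_j$ and $W$ are now taken at $q=1$. So $\tau_k$ is holomorphic for $|\operatorname{Im}x|<\pi n/2$, and
$$|\tau_k(x+\mathrm iy)|\le e^{k\bar a(x-x')}\tau_k(x'),\qquad x'=x+n\log\cos(y/n). \tag{8}$$

**Proposition 11.** *For real $x$ and $|y|\le\pi$, we have $|\tau_k(x+\mathrm iy)|\ge\tau_k(x)>0$.*

*Proof.* We use Bondesson's idea of hyperbolic complete monotonicity [Bo]. For real $z$, write $\tau_k(x+z)\tau_k(x-z)$ as a double integral, with $\log t=\eta+\zeta$ in one copy and $\log t=\eta-\zeta$ in the other.

The product of the monomial factors does not involve $\zeta$ or $z$. For fixed $\eta$, the remaining integrand is
$$\exp\Big(-\sum_eJ_e\cosh(\zeta_{\rm head}-\zeta_{\rm tail})\Big),\qquad J_e>0,$$
with $\zeta=0$ at the source and $\zeta=z$ at the sink.

Integrate out the variables $\zeta$ one at a time, using
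$$\int_{\mathbb R}e^{-\sum_iJ_i\cosh(\zeta-\zeta_i)}d\zeta=\int_0^\infty\exp\Big(-s-\frac1{4s}\sum_{i,j}J_iJ_j\cosh(\zeta_i-\zeta_j)\Big)\frac{ds}s .$$
This identity is the substitution $s=\frac12\sum_iJ_ie^{\zeta-\zeta_i}$. Each step yields a positive mixture of integrands of the same form, on a graph with one vertex fewer. By Tonelli's theorem,
$$\tau_k(x+z)\tau_k(x-z)=\int_{[0,\infty)}e^{-J\cosh z}\,\mathfrak m_x(dJ)$$
for a positive measure $\mathfrak m_x$.

The left side is even in $z$, so it is an analytic function of $\cosh z$ near $(-1,\infty)$. By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. Hence the identity persists for $\cosh z>-1$. Taking $z=\mathrm iy$ gives
$$|\tau_k(x+\mathrm iy)|^2=\int e^{-J\cos y}\,\mathfrak m_x(dJ)\ge\tau_k(x)^2$$
for $|y|<\pi$. Continuity covers $|y|=\pi$. ∎

So $u_k=\log|\tau_k|$ is harmonic near the closed strip $|y|\le\pi$. It is even in $y$ and minimal at $y=0$. In particular, $u_k$ is concave along the real axis.

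**Proposition 12.** *For $2\le k\le n-2$ and real $x$,*
$$u_{k+1}(x)+u_{k-1}(x)-2u_k(x+\mathrm i\pi)=\log\Big(\frac1\pi\,\partial_yu_k(x+\mathrm i\pi)\Big). \tag{9}$$

*Proof.* Let $\phi=\tau_1$. For positive $a_j$, Mellin inversion gives
$$\phi(x)=\frac1{2\pi\mathrm i}\int_{\mathrm i\mathbb R}e^{-xz}\prod_j\Gamma(z+a_j)\,dz .$$
Thus $\prod_j(a_j-\partial_x)\phi=e^x\phi$, and $\phi$ is entire. We claim that for $0<k<n$,
$$\tau_k(x)=(-2\pi\mathrm i)^{-\binom k2}\operatorname{Wr}\big(\phi(x+\pi\mathrm i(2l-k-1)):1\le l\le k\big), \tag{10}$$
where Wr is the Wronskian. Adding a constant $s$ to all $a_j$ multiplies both sides by $e^{ksx}$, so we may shift $a$ freely.

*Case $k\le m$.* Take all $a_j>0$. For $\mathbf b=(b_1,\dots,b_N)$ with $k\le N\le m$, consider the part of the grid formed by diagonals $1,\dots,N$. Fix its last diagonal to be $\mathbf y\in\mathbb R^k_{>0}$. Let $\Phi_{\mathbf b}(\mathbf y)$ be the integral over the other entries, with measure $\prod dt/t$, of
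$$\prod_{l\le N}(d_l/d_{l-1})^{b_l}\exp\Big(-\sum_et_e\Big).$$
The sum runs over the edges of this part, including the source edge. Let $\Psi_{\mathbf z}$ be the same integral for $N=k$, without the source edge. It is the $GL_k$ Whittaker function.

We use three facts from [OSZ, Section 2 and Corollary 3.5], where they are written in the variables $1/t$. Integrals in $\mathbf y$ are against $\prod dy_i/y_i$.

- The map $f\mapsto\int f\Psi_{\mathbf z}$ is an $L^2$ isometry for the measure $\mathfrak s(d\mathbf z)=\frac1{(2\pi\mathrm i)^kk!}\prod_{i\ne j}\Gamma(z_i-z_j)^{-1}d\mathbf z$ on $(\mathrm i\mathbb R)^k$.
- We have $\int\Phi_{\mathbf b}\Psi_{\mathbf z}=\prod_{i,j}\Gamma(z_i+b_j)$ when all $\operatorname{Re}(z_i+b_j)>0$.
- We have $\Psi_{\mathbf z}(\mathbf y')=q^{\sum z_i}\Psi_{-\mathbf z}(\mathbf y)$, where $y_i'=q/y_{k+1-i}$.

For $\mathbf b>0$ we also have $\Phi_{\mathbf b}\in L^2$. Indeed, $\int\Phi_{\mathbf b}^2$ has a log-concave integrand in the variables $\log t$. Along any ray, either some $t_e$ grows exponentially, or all ratios $d_l/d_{l-1}$ are nonincreasing and one of them decays exponentially.

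Cut the grid along diagonal $k$. Rotate the second piece by $180^\circ$ and replace $t$ by $q/t$ on it. Lemma 7(c) and Parseval's identity give
$$\tau_k=\int\Phi_{(a_1,\dots,a_k)}(\mathbf y)\,\Phi_{(a_n,\dots,a_{k+1})}(\mathbf y')=\int e^{-x\sum z_i}\prod_{i,j}\Gamma(z_i+a_j)\,\mathfrak s(d\mathbf z).$$
This is the Mellin–Barnes integral for the Grassmannian studied in [GLO, Ob]. Now use
$$\frac{-2\pi\mathrm i}{\Gamma(z)\Gamma(-z)}=z\,(e^{\pi\mathrm iz}-e^{-\pi\mathrm iz}),$$
two Vandermonde determinants, and Andréief's identity. The result is (10). All integrals converge absolutely, since $k-1<n/2$.

*Case $k>m$.* Transposing $t$ shows that
$$\tau_k(x;a_1,\dots,a_n)=e^{n\bar ax}\,\tau_m(x;-a_n,\dots,-a_1).$$
It suffices to prove the same symmetry for the right side of (10). By continuity, we may assume that no two $a_j$ differ by an integer.

Let $f_j=e^{a_jx}(1+O(e^x))$ be the Frobenius solutions of $\prod_l(a_l-\partial_x)f=(-1)^{k-1}e^xf$. Expand $\phi$ by residues, and apply the Cauchy–Binet and reflection formulas. The right side of (10) becomes
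$$\sum_{|I|=k}\ \prod_{i\in I,\ l\notin I}\Gamma(a_l-a_i)\;Y_I(x),$$
where $Y_I$ is $\operatorname{Wr}(f_i:i\in I)$, normalized to have leading coefficient 1.

The differential equation for $(m,-a)$ is the adjoint of the one for $(k,a)$. Its Frobenius solutions are therefore proportional to $\operatorname{Wr}(f_l:l\ne j)/\operatorname{Wr}(f_1,\dots,f_n)$. The denominator is a constant times $e^{n\bar ax}$, by Abel's formula. By Jacobi's theorem on complementary minors, the normalized Wronskian of the adjoint solutions indexed by $I^c$ is $e^{-n\bar ax}Y_I$. The Gamma factors for $(I,a)$ and $(I^c,-a)$ agree. This proves (10).

Finally, apply the identity
$$\operatorname{Wr}(\phi_1,\dots,\phi_{k+1})\operatorname{Wr}(\phi_2,\dots,\phi_k)=\operatorname{Wr}\big(\operatorname{Wr}(\phi_1,\dots,\phi_k),\operatorname{Wr}(\phi_2,\dots,\phi_{k+1})\big)$$
to $\phi_l=\phi(x+\pi\mathrm i(2l-k-2))$. By (10),
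$$-2\pi\mathrm i\,\tau_{k+1}(x)\tau_{k-1}(x)=2\mathrm i\operatorname{Im}\big(\overline{\tau_k}\,\tau_k'\big)(x+\mathrm i\pi).$$
Since $\partial_yu_k=-\operatorname{Im}(\tau_k'/\tau_k)$, this is (9). ∎

## 6. Asymptotics of $\tau_k$

Put $F_n(k/n,h)=n^{-2}\log\tau_k(nh)$. Equation (9) is a nonlinear boundary condition for the harmonic functions $u_k$. It behaves like a monotone approximation scheme, in the sense of [BS], for the equation $\mathcal N[F]=0$.

Below, $Q$ is a compact rectangle in $\Sigma$. In expressions involving $F_n$, the variable $\rho$ is restricted to $\frac1n\mathbb Z$, and the sides of $Q$ are rounded inwards.

**Lemma 13.** *Let $a=a^{(n)}$ have uniformly bounded entries, and let $F_n$ be uniformly bounded near $Q$. Let $G$ be smooth near $Q$, with $G_{hh}<0$. If $\mathcal N[G]<0$ on $Q$, then*
$$\max_Q(F_n-G)\le\max_{\partial Q}(F_n-G)+o(1).$$
*If $\mathcal N[G]>0$ on $Q$, the same holds for $G-F_n$.*

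*Proof.* By concavity, $F_n$ is uniformly Lipschitz in $h$ near $Q$. So (8) and Proposition 11 give
$$u_k(x+\mathrm iy)=u_k(x)+O(1)\quad\text{for }(k/n,x/n)\in Q,\ |y|\le\pi. \tag{11}$$

Suppose $\mathcal N[G]<0$. Put $\tilde v=-G_{hh}-\delta$, with $\delta>0$ so small that $\tilde v>0$ and $G_{\rho\rho}<\log\tilde v+\pi^2\tilde v$ on $Q$. Define
$$U_k(x+\mathrm iy)=n^2G(k/n,x/n)+\tfrac12y^2\,\tilde v(k/n,x/n).$$
Its Laplacian in $(x,y)$ is $-\delta+O(n^{-2})$. So $u_k-U_k$ is strictly subharmonic for large $n$.

Maximize $u_k-U_k$ over $(k/n,x/n)\in Q$ and $|y|\le\pi$. Suppose a maximum occurs with $(k/n,x/n)\notin\partial Q$. Then $|y|=\pi$, and by symmetry we may take $y=\pi$. At that point $\partial_yu_k\ge\partial_yU_k=\pi\tilde v$. By (9) and maximality,
$$\log\tilde v\le U_{k+1}(x)+U_{k-1}(x)-2U_k(x+\mathrm i\pi)=G_{\rho\rho}-\pi^2\tilde v+o(1).$$
This is impossible for large $n$. So the maximum lies over $\partial Q$, and (11) gives the claim.

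If $\mathcal N[G]>0$, take $\tilde v=-G_{hh}+\delta$ and minimize. Every inequality reverses. ∎

**Lemma 14.** *For $a=0$,*
$$\Big|F_n(\rho,h)+\frac{e^h\sin\pi\rho}{n\sin(\pi/n)}\Big|\le C\rho(1-\rho)E(h).$$

*Proof.* By transposition, assume $k\le m$. Write $\langle l\rangle=\sin(\pi l/n)$. Put $\varphi_e=\langle k\rangle/\langle1\rangle$ on the source and sink edges. On the other edges put
$$\varphi_{(i,j)\to(i,j+1)}=\frac{\langle j\rangle\langle m-j\rangle}{\langle i+j\rangle\langle i+j-1\rangle},\qquad
\varphi_{(i,j)\to(i+1,j)}=\frac{\langle i\rangle\langle k-i\rangle}{\langle i+j\rangle\langle i+j-1\rangle}.$$
The inflow and outflow at $(i,j)$ both equal $\langle k+j-i\rangle/\langle i+j-1\rangle$, so $\varphi$ is a flow. Each path from source to sink has $n$ edges, and the product of the $\varphi_e$ along it is 1. In particular,
$$W_*:=\sum_e\varphi_e=n\langle k\rangle/\langle1\rangle\le\pi km .$$

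We can therefore write $t_e=e^h\varphi_ee^{\zeta_e}$. Here $\zeta_e$ is the increment of a vertex function $\zeta$ that vanishes at the source and sink. Then $\Omega$ is Lebesgue measure in $\zeta$, and $\sum_e\varphi_e\zeta_e=0$.

For the lower bound, restrict the integral to $|\zeta|\le\min(1,e^{-h})$ at every vertex. This gives $\log\tau_k\ge-e^hW_*-CkmE(h)$.

For the upper bound, put $\chi(z)=e^z-1-z$, which is at least $\max(0,|z|-1)$. For any $\delta>0$,
$$W=\delta W_*(1+h-\log\delta)+\delta\sum_e\varphi_e\,\chi(\zeta_e+h-\log\delta).$$
In the sum, keep only the source edge, the edges $(i,1)\to(i+1,1)$, and the edges $(i,j)\to(i,j+1)$ with $j<m$. These $km$ edges form a tree, so their increments are coordinates for $\Omega$.

Each $\varphi_e$ is at least its numerator, and $\sum_{l=1}^{n-1}|\log\langle l\rangle|\le Cn$. So the sum of $\log(1+1/\varphi_e)$ over the tree is at most $Ckm$. Since $\int e^{-A\chi}\le C(1+1/A)$ for $A>0$, we get
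$$\log\tau_k\le-\delta W_*(1+h-\log\delta)+km\big(C+\log(1+1/\delta)\big).$$
Take $\delta=e^h$ if $h\ge0$, and $\delta=1/(1+|h|)$ if $h<0$. ∎

**Proposition 15.** *For $a=0$, $F_n\to F$ locally uniformly on $\Sigma$.*

*Proof.* Fix $\eta\in(0,1)$. By (6) and Lemma 14, for all large $R$ and $n$ and all $\rho$,
$$F(\rho,R+\eta)\le F_n(\rho,R)\le F(\rho,R-\eta).$$
For $\eta'>0$ define
$$G_\pm=F(\rho,h\mp\eta)\pm\eta'\rho(1-\rho)(R+1-h).$$
Then $\mathcal N[G_\pm]=\mp2\eta'(R+1-h)$, and $G_-\le F_n\le G_+$ at $h=R$. The same inequalities hold at $h=-R'$ for large $R'$, because $E(-R')=o(R')$. For $\rho\in\{\rho_0,1-\rho_0\}$ and $-R'\le h\le R$, all three functions are $O(\rho_0)$.

Apply Lemma 13 on $[\rho_0,1-\rho_0]\times[-R',R]$. Then let $n\to\infty$, $\rho_0\to0$, $\eta'\to0$ and $\eta\to0$, in that order. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Put $H^n_\alpha(k/n,h)=\Lambda_k(\alpha)/n$, and interpolate linearly in $\rho$. By Lemma 6, these functions are locally bounded and locally equi-Lipschitz in $(\rho,h,\alpha)\in\Sigma\times(0,\infty)$. Let $\tilde H_\alpha$ be a locally uniform subsequential limit. We show that $\tilde H_\alpha=H_\alpha$.

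Fix $\alpha$ and put
$$G_\alpha=\int_0^\alpha\tilde H_{\alpha'}\,d\alpha' .$$
This is a continuous function on $\Sigma$, because $\rho h\le\tilde H_{\alpha'}\le\tilde H_\alpha$.

Let $F_n^\epsilon$ be the function $F_n$ for the vector $a$ of Lemma 10, with $N=\lfloor\epsilon n\rfloor$. Apply that lemma at each $\alpha'\in(0,\alpha)$ with $s=\alpha'+\sqrt\epsilon$. Its error term, divided by $n$, tends to 0 as $\epsilon\to0$ for each fixed $\alpha'$, uniformly in $n$. Integrate in $\alpha'$, using bounded convergence and Proposition 15. Along the subsequence, for every rectangle $Q$,
$$\limsup_{n\to\infty}\ \sup_Q|F_n^\epsilon-F-\epsilon G_\alpha|=o(\epsilon). \tag{12}$$

Let $K$ be smooth with $LK<0$ on $Q$. Then
$$\mathcal N[F+\epsilon K]=\epsilon LK+O(\epsilon^2)<0$$
for small $\epsilon$. Apply Lemma 13 to $F_n^\epsilon$ and $F+\epsilon K$. Use (12), divide by $\epsilon$, and let $\epsilon\to0$. This shows that $G_\alpha-K$ attains its maximum over $Q$ on $\partial Q$. In the same way, if $LK>0$, it attains its minimum on $\partial Q$.

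So $G_\alpha$ is a viscosity solution of $LG_\alpha=0$. The operator $L$ is linear and elliptic with smooth coefficients. Comparison with solutions of the Dirichlet problem on small discs shows that $G_\alpha$ is a classical solution. The function $\tilde H_\alpha$ is a locally uniform limit of difference quotients of $G_\alpha$ in $\alpha$. Hence $L\tilde H_\alpha=0$.

By Lemma 6(c), with $\nu$ arbitrarily small, $\tilde H_\alpha-\rho\max(h,\psi(\alpha))$ vanishes at the boundary of $\Sigma$. By Lemma 5(b), $\tilde H_\alpha-H_\alpha$ is therefore annihilated by $L$ and vanishes at the boundary. The maximum principle gives $\tilde H_\alpha=H_\alpha$.

Lemma 6(c) also shows that, for fixed $h$, the convergence is uniform up to $\rho=0$ and $\rho=1$. ∎

### Proof of Theorem 2

In a perfect matching, the number $k$ of black vertices matched southwards is the same in every row. Record alternately the set of white vertices matched northwards and the set of black vertices matched southwards.

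The transfer from a white row to the next black row is $e^{k\ell}M_k(g)$. The transfer from a black row to the next white row moves the complementary set, each element staying or moving one place to the right. After the relabelling $I\mapsto I^*$, this is $M_m$ with the weights $\tilde g$ in reverse order. The diagonal conjugations of Section 3 agree for the two matrices, because $\sum_{j\in I^*}j-\sum_{j\in I}j$ does not depend on $I$.

Let $0<k<n$. By Lemma 7, duality sends $\mu_0$ on $\mathcal X_k$ to $\mu_0$ on $\mathcal X_m$, and it fixes $p_1$. By Proposition 9, both half-steps therefore preserve $\mu_0$. Their mean increments of $\log p_1$ are $k\ell+\Lambda_k(\alpha)$ and $\Lambda_{n-k}(\beta)$.

As in the proof of (7), the Lyapunov exponent of the full step is the sum of these two means. For $k=0$ and $k=n$ the matrices are scalars, and the same formula holds. Traces grow at the same rate as norms, as in Section 3. Hence
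$$\lim_{T\to\infty}\frac1T\log Z_{n,T}=\max_k\big[\Lambda_k(\alpha)+\Lambda_{n-k}(\beta)+k\ell\big]$$
almost surely. The uniform convergence in Theorem 1 finishes the proof. ∎

### Proof of Corollary 3

(i) By (1) and Lemma 4, $H_\alpha$ is jointly analytic in $(\rho,h,\alpha)$. By Lemma 6(b), it is convex in $h$. We show that $\partial_h^2H_\alpha>0$.

Suppose this derivative vanishes at some point. Then $\partial_\rho^2H_\alpha$ vanishes there too. Subtracting a combination of $1,\rho,h,\rho h$ leaves a function annihilated by $L$ that vanishes to order at least 3 at that point. This function is not identically zero, because $H_\alpha$ is not affine in $h$, by Lemma 5(b).

Let $P$ be its leading homogeneous Taylor term. After a rescaling of $h$, the polynomial $P$ is harmonic. Then $P_{hh}$ is a nonnegative harmonic polynomial vanishing at the origin, so $P_{hh}=0$. It follows that $P_{\rho\rho}=0$, which is impossible in degree at least 3.

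Thus $S_{hh}>0$ on both lattices. By Lemma 5(b), $h\mapsto S_h$ maps $\mathbb R$ onto $(0,\rho)$ and $(0,1)$, respectively. Also $LS=0$, since $v(1-\rho,h)=v(\rho,h)$. So $\sigma$ is analytic, with
$$\sigma_{ss}=1/S_{hh}>0,\qquad\det\operatorname{Hess}\sigma=-S_{\rho\rho}/S_{hh}=\kappa .$$

(ii) By (2), at fixed $h=\psi(c_0)$,
$$v=\frac{\rho}{\psi'(c_0)}+O(\rho^2),\qquad c=c_0+v\,\frac{\psi''(c_0)}{\psi'(c_0)}+O(\rho^2).$$
Insert these in (1) and use (2) again. The constant $B$ is positive because $\psi'$ is strictly log-convex.

(iii) Take $\alpha=\beta=\epsilon$, $h=-\delta/\epsilon$ and $\ell=0$. Write each random weight as $g'e^{-X/\epsilon}$, where $g'\sim\mathrm{Ga}(1+\epsilon)$ and $X\sim\mathrm{Exp}(1)$ are independent. Then $-\epsilon\log Z_{n,T}$ differs from the minimum cost by at most $\epsilon(nT\log4+\sum|\log g'|)$. In the limit, this is $O(\epsilon)$ per black vertex.

By concavity and symmetry, the maximum in Theorem 2 equals $2H_\epsilon(\frac12,h)$. For $\rho\le\frac12$ we have $c\ge0$. So (5) gives $R_0\sim\epsilon/\delta$ and $c/R_0=1-2\rho+o(1)$, uniformly in $\rho$. Applying (5) again at $(c+\epsilon,v)$ gives
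$$-2\epsilon H_\epsilon(\tfrac12,-\delta/\epsilon)\longrightarrow2\int_0^{1/2}\frac{\delta\,d\rho}{\sqrt{1+2\delta(1-2\rho)+\delta^2}}=1+\delta-\sqrt{1+\delta^2}.\qquad∎$$

**Remark.** The form of $\omega$ and $\lambda$ was suggested by applying the conformal map of Claeys and Wang [CW] to the Mellin–Barnes integral in Section 5. The proofs do not use that computation.

## References

- [BK] A. Berenstein, D. Kazhdan, Geometric and unipotent crystals II, *Contemp. Math.* 433 (2007).
- [BLD] G. Barraquand, P. Le Doussal, A stationary model of non-intersecting directed polymers, *J. Phys. A* 56 (2023).
- [Bo] L. Bondesson, *Generalized Gamma Convolutions and Related Classes of Distributions and Densities*, Springer, 1992.
- [BPZ] A. Bufetov, L. Petrov, P. Zografos, Domino tilings of the Aztec diamond in random environment and Schur generating functions, preprint (2025).
- [BS] G. Barles, P. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Anal.* 4 (1991).
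- [C] M. Ciucu, Perfect matchings and perfect powers, *J. Algebraic Combin.* 17 (2003); arXiv:math/0501521.
- [CGS] I. Corwin, Y. Gu, E. Sorensen, Periodic Pitman transforms and jointly invariant measures, preprint (2024).
- [CKP] H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, *J. Amer. Math. Soc.* 14 (2001).
- [CSS] I. Corwin, T. Seppäläinen, H. Shen, The strict-weak lattice polymer, arXiv:1409.1794.
- [CW] T. Claeys, D. Wang, Random matrices with equispaced external source, *Comm. Math. Phys.* 328 (2014).
- [DL] A. De Luca, P. Le Doussal, Free energy distribution for two non-crossing directed polymers on the cylinder, arXiv:2611.23981.
- [DV] M. Duits, R. Van Peski, The Gamma-disordered Aztec diamond, arXiv:2512.03033.
- [EK] T. Emig, M. Kardar, Probability distributions of line lattices in random media from the 1D Bose gas, *Nucl. Phys. B* 604 (2001).
- [FZ] S. Fomin, A. Zelevinsky, Total positivity: tests and parametrizations, *Math. Intelligencer* 22 (2000).
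- [GLO] A. Gerasimov, D. Lebedev, S. Oblezin, Parabolic Whittaker functions and topological field theories I, arXiv:1002.2622.
- [JO] S. Johnston, N. O'Connell, Scaling limits for non-intersecting polymers and Whittaker measures, arXiv:1909.03219.
- [Ka] M. Kardar, Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities, *Nucl. Phys. B* 290 (1987).
- [KN] M. Kardar, D. Nelson, Commensurate-incommensurate transitions with quenched random impurities, *Phys. Rev. Lett.* 55 (1985).
- [KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, *Ann. of Math.* 163 (2006).
- [LS] G. Letac, V. Seshadri, A characterization of the generalized inverse Gaussian distribution by continued fractions, *Z. Wahrsch. Verw. Gebiete* 62 (1983).
- [MR] B. Marsh, K. Rietsch, The B-model connection and mirror symmetry for Grassmannians, arXiv:1307.1085.
- [MT] Q. Moulard, F. Toninelli, Dimers with layered disorder, arXiv:2507.11964.
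- [Ob] S. Oblezin, On parabolic Whittaker functions, arXiv:1011.4250.
- [OO] N. O'Connell, J. Ortmann, Tracy–Widom asymptotics for a random polymer model with gamma-distributed weights, *Electron. J. Probab.* 20 (2015).
- [OSZ] N. O'Connell, T. Seppäläinen, N. Zygouras, Geometric RSK correspondence, Whittaker functions and symmetrized random polymers, *Invent. Math.* 197 (2014); arXiv:1210.5126.
- [P] J. Propp, Generalized domino-shuffling, *Theoret. Comput. Sci.* 303 (2003).
- [ZLH] C. Zeng, P. Leath, T. Hwa, Thermodynamics of mesoscopic vortex systems in 1+1 dimensions, *Phys. Rev. Lett.* 83 (1999).
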